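\documentclass[11pt]{article}
\title{Graphs of Maximum Degree Three Can Have\\ Arbitrarily Large Degree Ramsey Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{obse}[theo]{Observation}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\sgn}{\mathsf{sgn}}
\newcommand{\pr}{\mathsf{Pr}}
\newcommand{\ex}{\mathsf{E}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cW}{{\cal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{H^{\star}}

\begin{document}
\maketitle

\begin{abstract}
The \emph{degree Ramsey number} of a graph $G$ is the least $D$ for which some graph of maximum degree $D$ contains a monochromatic copy of $G$ in every red/blue coloring of its edges. It has been an open problem whether this number is bounded by a function of the maximum degree of $G$. We show that it is not: for every large $n$ there is a graph on $n$ vertices with maximum degree $3$ whose degree Ramsey number exceeds $2^{(\log n)^{1/50}}$. The same graphs settle the corresponding question for vertex colorings.
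\end{abstract}

\section{Introduction}

Let $G$ and $H$ be graphs, called the \emph{target} and the \emph{board}. We say that $H$ is \emph{Ramsey for $G$} if every red/blue coloring of $E(H)$ has a monochromatic copy of $G$. By strategy stealing, Maker can occupy a copy of $G$ in the Maker/Breaker game on the edges of such a board. The \emph{degree Ramsey number} $R_{\Delta}(G)$ is the smallest maximum degree of a board which is Ramsey for $G$. The number of vertices of the board is not restricted.

Gebauer \cite{G} proved that if $G$ has $n$ vertices and maximum degree $d$, then Maker can occupy $G$ on a suitable board with $O_{d}(n)$ edges. The maximum degree of her board is also bounded in terms of $d$. R\"odl and Szemer\'edi \cite{RS} showed that the first of these two properties can be unattainable for Ramsey boards. Whether the second can always be attained is the main open question on degree Ramsey numbers: is $R_{\Delta}(G)$ bounded by a function of the maximum degree of $G$? (See Horn, Milans and R\"odl \cite{HMR} and the survey \cite{CFS}.) Collado and Mubayi \cite{CM} recently asked the same question for vertex colorings.

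We answer both questions in the negative, already for maximum degree $3$ and two colors.

\begin{theo} \label{theo:main}
For every sufficiently large $n$ there is a connected graph $G$ on $n$ vertices with maximum degree $3$ which has the following property. Every graph $H$ with maximum degree at most $2^{(\log n)^{1/50}}$ has a set $R \subseteq V(H)$ such that each copy of $G$ in $H$ contains both a vertex of $R$ and a vertex at distance at least $2$ from $R$ in $H$.
\end{theo}

\begin{coro} \label{coro:main}
Let $G$ and $H$ be as in Theorem \ref{theo:main}.
\begin{itemize}
\item[(i)] $H$ is not Ramsey for $G$. Hence $R_{\Delta}(G) > 2^{(\log n)^{1/50}}$.
\item[(ii)] $V(H)$ has a red/blue coloring without a monochromatic copy of $G$.
\item[(iii)] $E(H)$ has a red/blue coloring with no red copy of $G$ and no blue odd cycle.
\end{itemize}
Moreover, for every $g$ the degree Ramsey number is unbounded on the bipartite graphs with maximum degree $3$ and girth at least $g$.
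\end{coro}
\begin{proof}
For (i) color an edge red if and only if it meets $R$. For (ii) color a vertex red if and only if it lies in $R$. For (iii) color an edge blue if and only if exactly one of its ends lies in $R$, and recall that $G$ is connected.

For the last statement fix $D \geq 2$ and an even $\ell \geq \max(g,2)$, and take $n$ with $2^{(\log n)^{1/50}} \geq D^{\ell+1}$. Obtain $G'$ from $G$ by replacing every edge with a path of length $\ell$. Given a board $H'$ of maximum degree at most $D$, apply Theorem \ref{theo:main} to the graph which joins any two vertices at distance at most $\ell$ in $H'$. The branch vertices of a copy of $G'$ in $H'$ span a copy of $G$ in that graph. So the coloring from (i), applied to $H'$, has no monochromatic $G'$.
\end{proof}

Degree Ramsey numbers go back to Burr, Erd\H{o}s and Lov\'asz \cite{BEL}, who determined them for stars and complete graphs. They are bounded in terms of the maximum degree for trees (see \cite{KMW}), for cycles \cite{JMW}, and for closed blowups of trees \cite{HMR}, and therefore for graphs of bounded treewidth. Collado and Mubayi \cite{CM} showed that for vertex colorings a board of bounded degree always exists if any subdivision of $G$ is accepted in place of $G$. The lower bounds of R\"odl and Szemer\'edi \cite{RS} and of Tikhomirov \cite{T} on size Ramsey numbers apply only to boards with $n^{1+o(1)}$ edges, and so they do not bound $R_{\Delta}(G)$. We have not tried to optimize the exponent $1/50$.

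Our proof uses several earlier ideas. The gadgets of Lemma \ref{lemm:gadgets} are a variant of those in \cite{RS, T}, and the proof of that lemma follows Tikhomirov. Lemma \ref{lemm:lists} belongs to the list coloring problem for bipartite graphs raised by Alon and Krivelevich \cite{AK}. We need it only as a tool and claim no priority for it; its proof fixes variables gradually, in the spirit of Beck and Fiala \cite{BF}. Lemma \ref{lemm:walls} combines a fixed point theorem with concentration of measure, as was done by Azrieli and Shmaya \cite{AS} for Lipschitz games and by Yu and Yu \cite{YY} for list coloring. The clean markings of Section \ref{sec:markings} are modeled on the covers used to study dimension growth \cite{DS}.

\paragraph{Notation}
All graphs are finite. We write $\log$ for the binary logarithm and $[L]$ for $\{1, \ldots, L\}$. A \emph{copy} of $G$ is a subgraph isomorphic to $G$, not necessarily induced. The \emph{ball} $B_{\rho}(x)$ consists of the vertices $y$ with $\dist(x,y) \leq \rho$. In a graph of maximum degree at most $D$, where $D \geq 2$, it has at most $D^{\rho+1}$ vertices. A complete binary tree of \emph{depth} $h$ has $2^{h}$ leaves.

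\section{Proof of Theorem \ref{theo:main}}

The target will encode two grids of high dimension, whose coordinates are recorded by gadgets. Every vertex of the board is close to only few of these gadgets. We use this to find two families of functions on the board, each of which is mostly locally constant. The first grid forces many functions of the first family to fail near one point, and such points will make up $R$. A copy of the second grid close to $R$ would bring together more failures than can occur in one ball.

\subsection{Three Auxiliary Lemmas}

We start with the gadgets. A \emph{copy at $x$} of a rooted graph is a copy whose root is the vertex $x$.

\begin{lemm} \label{lemm:gadgets}
Let $q \geq 4$ be an integer and let $D = 2^{q}$. There are connected rooted graphs $F_{j}$, $j \in [2^{D}]$, each with at most $4D^{6}$ vertices, maximum degree $3$ and a root of degree $2$, such that the following holds. If $x$ is a vertex of a graph of maximum degree at most $D$, then at most $2^{13q^{2}}$ indices $j$ are such that $F_{j}$ has a copy at $x$.
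\end{lemm}
\begin{proof}
Let $\ell = D^{6}$ and take a complete binary tree of depth $6q+1$. It has fewer than $4\ell$ vertices, and each of its two halves has $\ell$ leaves. Obtain $F_{j}$ by adding a uniformly random perfect matching between these two sets of leaves, independently for every $j$.

A copy of $F_{j}$ at $x$ lies within distance $6q+1$ of $x$. So it suffices to consider graphs of maximum degree at most $D$ on the vertex set $[s]$, where $s = D^{6q+2}$, with $x = 1$. There are at most $2^{r}$ such graphs, where $r = s^{2} \leq 2^{13q^{2}}$. Fix one of them. The tree has at most $D^{4\ell}$ embeddings with root $x$, and each embedding is compatible with at most $D^{\ell}$ matchings. Hence $F_{j}$ has a copy at $x$ with probability at most
\[
D^{5\ell}/\ell! \leq (e/D)^{\ell} \leq 2^{-\ell}.
\]
The probability that this happens for $r$ indices in one of our graphs is therefore at most $2^{r} \cdot 2^{Dr} \cdot 2^{-\ell r} < 1$.
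\end{proof}

The second lemma is linear algebra. Let $M$ be a bipartite multigraph in which every edge $e$ has a color and a weight $w_{e} > 0$. Let $E(x)$ be the set of edges at $x$, and let $E(x,c)$ be the set of those with color $c$. We denote their total weights by $w(x)$ and $w(x,c)$. For $\delta \in \mathbb{R}^{E(M)}$ put
\[
\|\delta\|^{2} = \sum_{e} w_{e}\delta_{e}^{2}, \qquad
\cD(\delta) = \sum_{x,c} \ \min_{a \in \mathbb{R}} \sum_{e \in E(x,c)} w_{e}(\delta_{e} - a)^{2}.
\]
Each minimum is attained at the weighted mean. Thus $\cD$ is a positive semidefinite quadratic form, and $\cD(\delta) \leq 2\|\delta\|^{2}$.

\begin{lemm} \label{lemm:spectral}
Let $0 < \theta \leq 1/24$. Suppose that $M$ has an edge and that $w(x,c) \leq \theta^{2} w(x)$ for all $x$ and $c$. Then there is a $\delta \neq 0$ such that $\cD(\delta) \leq 100\,\theta\|\delta\|^{2}$ and $\sum_{e \in E(x)} w_{e}\delta_{e} = 0$ for every vertex $x$.
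\end{lemm}
\begin{proof}
Discard the isolated vertices, and give $\mathbb{R}^{V(M)}$ the norm $\|g\|^{2} = \sum_{x} w(x)g(x)^{2}$. Define $T \colon \mathbb{R}^{V(M)} \to \mathbb{R}^{E(M)}$ by $(Tg)_{e} = g(x) + g(y)$, where $x$ and $y$ are the ends of $e$. Its adjoint is given by
\[
(T^{*}\delta)(x) = \frac{1}{w(x)} \sum_{e \in E(x)} w_{e}\delta_{e},
\]
so we are looking for a $\delta$ in the kernel of $T^{*}$.

Let $\cS$ be spanned by the eigenvectors of $T^{*}T$ with eigenvalue at most $\theta$, and let $g_{1}, \ldots, g_{m}$ be an orthonormal basis of $\cS$. Since $M$ is bipartite, $T$ has a nonzero kernel, and so $m \geq 1$. One of the two sides of $M$, say $X$, satisfies
\begin{equation} \label{eq:side}
\frac{m}{2} \leq \sum_{i=1}^{m} \sum_{x \in X} w(x) g_{i}(x)^{2} \leq m.
\end{equation}
Let $\cW$ be the orthogonal sum of copies of $\cS$, one for every color. For ${\bf g} = (g^{c})_{c} \in \cW$ define $A{\bf g} \in \mathbb{R}^{E(M)}$ by $(A{\bf g})_{e} = g^{c}(x)$, where $c$ is the color of $e$ and $x$ is its end in $X$. By our assumption on the weights,
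\begin{equation} \label{eq:norm}
\|A{\bf g}\|^{2} = \sum_{c}\sum_{x \in X} w(x,c)\, g^{c}(x)^{2} \leq \theta^{2}\|{\bf g}\|^{2}.
\end{equation}
The vectors with $g_{i}$ in coordinate $c$ and zero elsewhere form an orthonormal basis of $\cW$. Let $\delta^{i,c}$ be their images under $A$. Then $\sum_{i,c}\|\delta^{i,c}\|^{2}$ is the double sum in \eqref{eq:side}.

To bound $\cD(\delta^{i,c})$ we take $a = g_{i}(x)$ at the pairs $(x,c)$ with $x \in X$, and $a = -g_{i}(y)$ at the pairs $(y,c)$ with $y \notin X$. This gives
\[
\sum_{c} \cD(\delta^{i,c}) \leq \|Tg_{i}\|^{2} \leq \theta.
\]
Since $\delta^{i,c}$ vanishes outside color $c$, the Cauchy--Schwarz inequality gives
\[
\|T^{*}\delta^{i,c}\|^{2} \leq \sum_{x} \frac{w(x,c)}{w(x)} \sum_{e \in E(x,c)} w_{e}(\delta^{i,c}_{e})^{2} \leq 2\theta^{2}\|\delta^{i,c}\|^{2}.
\]
Put $\cD'(\delta) = \cD(\delta) + \theta^{-1}\|T^{*}\delta\|^{2}$. We have shown that on $\cW$ the quadratic form $\cD'(A{\bf g})$ has trace at most $3\theta m$, while the form $\|A{\bf g}\|^{2}$ has trace at least $m/2$.

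Let $\cU$ be the subspace of all ${\bf g} \in \cW$ with $T^{*}A{\bf g} \perp \cS$. Its codimension is at most $m$. On $\cU$ the first form still has trace at most $3\theta m$, and by \eqref{eq:norm} the second has trace at least $m/2 - \theta^{2}m \geq m/4$. Hence there is a $\delta^{0} \in A\,\cU$ with $\|\delta^{0}\| = 1$ and $\cD'(\delta^{0}) \leq 12\theta$.

All eigenvalues of $T^{*}T$ on $\cS^{\perp}$ exceed $\theta$. So there is an $h \in \cS^{\perp}$ with $T^{*}Th = T^{*}\delta^{0}$, and
\[
\|Th\|^{2} = \langle h, T^{*}\delta^{0} \rangle \leq \theta^{-1}\|T^{*}\delta^{0}\|^{2} \leq 12\theta \leq 1/2.
\]
Let $\delta = \delta^{0} - Th$. Then $T^{*}\delta = 0$. In particular $\delta \perp Th$, and so $\|\delta\|^{2} = 1 - \|Th\|^{2} \geq 1/2$. Finally,
\[
\cD(\delta) \leq 2\cD(\delta^{0}) + 4\|Th\|^{2} \leq 4\cD'(\delta^{0}) \leq 48\theta \leq 96\,\theta\|\delta\|^{2}. \qedhere
\]
\end{proof}

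We now show that in a bipartite graph every vertex can keep almost half of a given list without conflicts. The error term does not depend on the number of vertices, which is what lets us handle boards of any size.

\begin{lemm} \label{lemm:lists}
Let $d \geq 3$ and $0 < \eps \leq 1/4$. Let $\Gamma$ be a bipartite graph of maximum degree at most $d$ in which every vertex $x$ has a finite set $S(x)$ of colors. Then there are subsets $S'(x) \subseteq S(x)$ such that $S'(x) \cap S'(y) = \emptyset$ for every edge $xy$, and
\[
|S'(x)| \geq \left(\tfrac{1}{2} - 2\eps\right)|S(x)| - 10^{5}\eps^{-4}\ln^{2} d \quad \text{for every vertex $x$.}
\]
\end{lemm}
\begin{proof}
Set
\[
\beta = \frac{\ln d}{\eps}, \qquad \theta = \frac{\eps}{100\beta}, \qquad k = \frac{2}{\theta^{2}} = 2 \cdot 10^{4}\eps^{-4}\ln^{2} d, \qquad N = |V(\Gamma)| + 1.
\]
Let $\sigma_{x} = 1$ on one side of $\Gamma$ and $\sigma_{x} = -1$ on the other. Define a continuous nondecreasing function $f$ by $f(h) = 0$ for $h \leq -1$, $f(h) = 1$ for $1 \leq h \leq \infty$, and
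\[
f(h) = \frac{e^{\eps h} - e^{-\eps}}{e^{\eps} - e^{-\eps}} \quad \text{for $-1 < h < 1$.}
\]
On $(-1,1)$ we have $f' > 0$ and $f'' = \eps f'$, and any two values of $f'$ differ by a factor of at most $e^{2\eps} < 2$. Moreover,
\begin{equation} \label{eq:start}
f(-\eps) = \frac{e^{\eps - \eps^{2}} - 1}{e^{2\eps} - 1} \geq \frac{\eps - \eps^{2}}{2\eps e^{2\eps}} \geq \frac{1}{2} - 2\eps.
\end{equation}

A \emph{status} declares every pair $(x,c)$ with $c \in S(x)$ to be \emph{won}, \emph{lost} or \emph{open}, subject to one rule: if $(x,c)$ is won, then $(y,c)$ is lost for every neighbor $y$ of $x$ with $c \in S(y)$. A status determines a bipartite multigraph $M$ on $V(\Gamma)$, which has an edge of color $c$ between $x$ and $y$ whenever $xy \in E(\Gamma)$ and both $(x,c)$ and $(y,c)$ are open. A \emph{position} consists of a status and a vector $z \in \mathbb{R}^{E(M)}$. The \emph{height} of an open pair is
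\[
h_{x,c} = -\frac{1}{\beta} \ln \sum_{e \in E(x,c)} \exp(-\beta\sigma_{x}z_{e}),
\]
which is $\infty$ if $E(x,c) = \emptyset$. Note that $h_{x,c} \leq \sigma_{x}z_{e}$ for every $e \in E(x,c)$, and that deleting edges from $M$ does not decrease any height.

The \emph{score} $\Phi_{x}$ of a vertex $x$ is the number of its won pairs plus the sum of $f(h_{x,c})$ over its open pairs, with a bonus of $k$ if $x$ has no open pair. Let
\[
\mu_{x} = N^{(1/2 - 2\eps)|S(x)| - \Phi_{x}}, \qquad \Psi = \sum_{x}\mu_{x}.
\]
If all pairs are open and $z = 0$, then all heights are at least $-\eps$, and \eqref{eq:start} shows that $\Psi \leq N$. Among the positions with $\Psi \leq N$ choose one with the fewest open pairs. If it has no open pair, let $S'(x)$ consist of the colors won by $x$. Since $\mu_{x} \leq N$, we get $|S'(x)| + k \geq (\frac{1}{2} - 2\eps)|S(x)| - 1$, and we are done.

So suppose that it has an open pair. Fix its status, and let $Z$ be the nonempty closed set of all $z$ with $\Psi \leq N$. By minimality, in a position with $z \in Z$ we cannot reduce the number of open pairs without decreasing some score. This has two consequences.
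\begin{itemize}
\item[(a)] \emph{For every $z \in Z$ all heights lie in $(-1,1)$.} Indeed, a pair of height at most $-1$ could be declared lost. So all heights exceed $-1$. Suppose that $h_{x,c} \geq 1$. An edge $e \in E(x,c)$ with other end $y$ would give $h_{y,c} \leq -\sigma_{x}z_{e} \leq -1$, so $E(x,c) = \emptyset$. Thus the pairs $(y,c)$ at the neighbors of $x$ are not open. They are not won either, since $(x,c)$ is open. Hence $(x,c)$ could be declared won.
\item[(b)] \emph{A vertex with an open pair has more than $k$ open pairs.} Otherwise all of them could be declared lost, with the bonus making up for the loss.
\end{itemize}
By (a), $M$ has an edge and $Z \subseteq (-1,1)^{E(M)}$. So $Z$ is compact, and $\Psi$ attains its minimum over $\mathbb{R}^{E(M)}$ at some $z \in Z$. Again by (a), $\Psi$ is smooth near $z$. We will find a direction in which its second derivative is negative.

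Let $\pi_{x,c}$ be the probability distribution on $E(x,c)$ proportional to $\exp(-\beta\sigma_{x}z_{e})$. Then $\partial h_{x,c}/\partial z_{e} = \sigma_{x}\pi_{x,c}(e)$. For an edge $e$ with ends $x,y$ and color $c$, the equation $\partial\Psi/\partial z_{e} = 0$ reads
\[
\mu_{x}f'(h_{x,c})\,\pi_{x,c}(e) = \mu_{y}f'(h_{y,c})\,\pi_{y,c}(e).
\]
Let $w_{e} > 0$ be this common value. Then $w(x,c) = \mu_{x}f'(h_{x,c})$ for every open pair, and (b) yields $w(x,c) \leq (2/k)\,w(x) = \theta^{2}w(x)$. Let $\delta$ be the vector given by Lemma \ref{lemm:spectral}.

Let $m_{x,c}$ and $v_{x,c}$ be the mean and the variance of $\delta$ under $\pi_{x,c}$. Then
\[
\sum_{x,c} w(x,c)\,v_{x,c} = \cD(\delta), \qquad \sum_{x,c} w(x,c)\,m_{x,c}^{2} = 2\|\delta\|^{2} - \cD(\delta).
\]
At $z$, the first and second derivatives of $h_{x,c}$ in direction $\delta$ are $\sigma_{x}m_{x,c}$ and $-\beta v_{x,c}$. Hence the first derivative of $\Phi_{x}$ is $\sigma_{x}\mu_{x}^{-1}\sum_{e \in E(x)} w_{e}\delta_{e} = 0$ for every $x$. The second derivative of $\Psi$ is therefore
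\[
-\ln N \cdot \sum_{x,c} w(x,c)\left(\eps m_{x,c}^{2} - \beta v_{x,c}\right) = -\ln N \cdot \left(2\eps\|\delta\|^{2} - (\eps + \beta)\cD(\delta)\right).
\]
This is negative, because $(\eps + \beta) \cdot 100\,\theta = \eps(1 + \eps/\beta) < 2\eps$. This contradicts the choice of $z$.
\end{proof}

\subsection{Labeled Graphs and Clean Markings} \label{sec:markings}

From now on the gadgets are represented by labels.

\begin{defi} (Labeled graph, realization)
A \emph{labeled graph} is a graph in which every vertex $v$ has a finite set $\Lambda(v)$ of positive integers, its \emph{labels}. It is \emph{$t$-bounded} if $|B_{1}(v)| \leq 2^{t}$ and $|\Lambda(v)| \leq 2^{t}$ for every vertex $v$. A \emph{realization} of a labeled graph $P$ in a labeled graph $\Hs$ is a map $\phi \colon V(P) \to V(\Hs)$ such that
\begin{itemize}
\item[(i)] adjacent vertices are mapped to equal or adjacent vertices, and
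\item[(ii)] $\Lambda(v) \subseteq \Lambda(\phi(v))$ for every $v \in V(P)$.
\end{itemize}
\end{defi}

The \emph{grid} $Q(m,L)$ is the labeled graph on $[L]^{m}$ in which $u$ and $v$ are adjacent if $\sum_{i}|u_{i} - v_{i}| = 1$, and in which $\Lambda(v) = \{v_{1}, \ldots, v_{m}\}$.

\paragraph{Construction of the target $G$}
Let $q$ be a sufficiently large power of two. Put $D = 2^{q}$ and $t = 16q^{2}$, and set
\begin{equation} \label{eq:parameters}
\begin{aligned}
\rho &= t^{5}, & K &= t^{3}\rho^{2} = t^{13}, & L &= 2^{2t\rho}, & m &= t^{9},\\
\rho' &= t^{16}, & K' &= t^{3}\rho'^{2} = t^{35}, & L' &= 2^{2t\rho'}, & b &= K/m = t^{4}.
\end{aligned}
\end{equation}
The grid $Q(m,L)$ has $2^{2t^{15}}$ vertices. Obtain $P_{1}$ from it by adding a complete binary tree of depth $2t^{15}$ whose leaves are the grid vertices; the new vertices have no labels. Let $P_{2} = Q(b,L')$, which has $2^{2t^{21}}$ vertices. Let $P$ be the disjoint union of $P_{1}$ and $P_{2}$ with one edge added between them.

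Since $q$ is large, every vertex $v$ of $P$ satisfies $\deg(v) + |\Lambda(v)| \leq 3m + 2 \leq D$, and every label is at most $L' \leq 2^{D}$. For every $v \in V(P)$ take a complete binary tree $T_{v}$ of depth $q$. For every edge $uv$ of $P$ join a leaf of $T_{u}$ to a leaf of $T_{v}$. For every $v$ and every $j \in \Lambda(v)$ join a leaf of $T_{v}$ to the root of a new copy of the graph $F_{j}$ from Lemma \ref{lemm:gadgets}. We use each leaf at most once. The resulting graph $G$ is connected and has maximum degree $3$, and
\begin{equation} \label{eq:size}
|V(G)| \leq |V(P)|\,(2D + 4D^{7}) \leq 2^{3t^{21}}.
\end{equation}

Let $H$ be a board of maximum degree at most $D$. We turn it into a labeled graph $\Hs$ on $V(H)$. Two distinct vertices are adjacent in $\Hs$ if their distance in $H$ is at most $2q+1$. A vertex $x$ has the label $j$ if $F_{j}$ has a copy in $H$ at some vertex within $H$-distance $q+1$ of $x$.

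\begin{obse} \label{obse:realization}
$\Hs$ is $t$-bounded, since $D^{2q+2} \leq 2^{t}$ and $D^{q+2} \cdot 2^{13q^{2}} \leq 2^{t}$. Every copy of $G$ in $H$ gives a realization of $P$ in $\Hs$, which maps $v$ to the vertex playing the role of the root of $T_{v}$.
\end{obse}

All balls and distances below refer to $\Hs$, except for distances between grid vertices, which are measured in the grid.

\begin{defi} (Clean marking)
An \emph{$L$-marking} of $\Hs$ is a function $\omega \colon V(\Hs) \to [L]$. It is \emph{clean} on a nonempty set $S \subseteq V(\Hs)$ if it is constant on $S$ and its value there is not a label of any vertex of $S$.
\end{defi}

A marking which is clean on $S$ is clean on every nonempty subset of $S$. Constant markings are usually clean on a given ball, but one needs exponentially many of them, in terms of the radius, to serve all balls. The next lemma shows that quadratically many markings suffice. We will use it for both rows of \eqref{eq:parameters}.

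\begin{lemm} \label{lemm:markings}
Let $t$ be a sufficiently large power of two, and let $\Hs$ be $t$-bounded. For any power of two $\rho \geq 2$ put $K = t^{3}\rho^{2}$ and $L = 2^{2t\rho}$. Then there are $L$-markings $\omega_{1}, \ldots, \omega_{K}$ such that, for every vertex $x$, at least $3K/4$ of them are clean on $B_{\rho}(x)$.
\end{lemm}
\begin{proof}
Call a sequence of markings \emph{$\gamma$-good} if, for every $x$, at least a $\gamma$-fraction of its members are clean on $B_{\rho}(x)$. At most $2^{t(\rho+1)} \leq L/8$ labels occur in a ball of radius $\rho$. So the sequence of the $L$ constant markings is $\frac{7}{8}$-good. Both $K$ and $L$ are powers of two and $K \leq L$. We halve the length of the sequence until it equals $K$.

Suppose that we have a $\gamma$-good sequence of length $2J$, where $J = 2^{i}K$ and $i \geq 0$. Write its members as $\omega_{c}^{+}, \omega_{c}^{-}$ with $c \in [J]$. Let $\Gamma$ be the bipartite graph with two vertices $x^{+}, x^{-}$ for every $x \in V(\Hs)$, in which $x^{+}y^{-}$ is an edge whenever $\dist(x,y) \leq 2\rho$. Its maximum degree is at most $d = 2^{2t\rho}$. Let $S(x^{\pm})$ be the set of those $c$ for which $\omega_{c}^{\pm}$ is clean on $B_{\rho}(x)$. We apply Lemma \ref{lemm:lists} with
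\[
\eps = 10\left(\frac{\ln^{2} d}{J}\right)^{1/5} \leq 10\left(\frac{2}{t}\right)^{1/5} 2^{-i/5} \leq \frac{1}{4},
\]
so that $10^{5}\eps^{-4}\ln^{2} d = \eps J$.

Let $\omega_{c}$ agree with $\omega_{c}^{+}$ on the union of the balls $B_{\rho}(x)$ with $c \in S'(x^{+})$, and with $\omega_{c}^{-}$ everywhere else. If $c \in S'(y^{-})$, then $B_{\rho}(y)$ is disjoint from this union. Hence $\omega_{c}$ is clean on $B_{\rho}(x)$ for every $c \in S'(x^{+}) \cup S'(x^{-})$. These two sets are disjoint, since $x^{+}x^{-}$ is an edge of $\Gamma$, and
\[
|S'(x^{+})| + |S'(x^{-})| \geq \left(\tfrac{1}{2} - 2\eps\right) \cdot 2\gamma J - 2\eps J \geq (\gamma - 6\eps)J.
\]
So $\omega_{1}, \ldots, \omega_{J}$ is $(\gamma - 6\eps)$-good. The total loss over all steps is at most $60(2/t)^{1/5}\sum_{i \geq 0} 2^{-i/5}$, which is less than $1/8$ for large $t$, whatever the value of $\rho$.
\end{proof}

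\subsection{Separating the Two Grids}

We need one lemma for each of the grids. They rest on three classical results; see \cite{K}, \cite{M} and \cite{HW}, respectively. Here $L \geq 2$.

\begin{theo} (Poincar\'e, Miranda) \label{theo:miranda}
Let $g_{1}, \ldots, g_{m} \colon [1,L]^{m} \to \mathbb{R}$ be continuous. Suppose that $g_{i}(p) \geq 0$ whenever $p_{i} = 1$, and $g_{i}(p) \leq 0$ whenever $p_{i} = L$. Then $g_{1}, \ldots, g_{m}$ have a common zero.
\end{theo}

\begin{theo} (McDiarmid) \label{theo:mcdiarmid}
Let $g$ be a function of $m$ independent random variables which changes by at most $1$ when one of them is changed. Then $\pr[\,|g - \ex g| \geq r\,] \leq 2\exp(-2r^{2}/m)$ for every $r > 0$.
\end{theo}

\begin{theo} (Lebesgue) \label{theo:lebesgue}
If the cube $[1,L]^{m}$ is covered by finitely many closed sets, none of which meets two opposite facets, then some point lies in at least $m+1$ of these sets.
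\end{theo}

The first lemma says that a grid of dimension $m$ makes any $m$ markings fail on a common ball of radius about $\sqrt{m \log m}$.

\begin{lemm} \label{lemm:walls}
Let $\phi$ be a realization of $Q(m,L)$ in $\Hs$, and let $\omega_{1}, \ldots, \omega_{m}$ be $L$-markings, not necessarily distinct. If $r > 0$ and $2m\exp(-2r^{2}/m) < 1$, then there is a grid vertex $v$ such that no $\omega_{i}$ is clean on $B_{r+1}(\phi(v))$.
\end{lemm}
\begin{proof}
Write $a_{i}(v) = \omega_{i}(\phi(v))$. Let $W_{i}$ be the set of grid vertices $v$ such that $a_{i}(v) = v_{i}$, or $a_{i}(v) \neq a_{i}(u)$ for some neighbor $u$ of $v$. If $v \in W_{i}$, then $\omega_{i}$ is not clean on $B_{1}(\phi(v))$, because $v_{i}$ is a label of $\phi(v)$ and $\phi$ does not increase distances. The set $W_{i}$ is nonempty, whether or not $a_{i}$ is constant. Define
\[
g_{i}(v) = \sgn(a_{i}(v) - v_{i}) \cdot \dist(v, W_{i}),
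\]
so that $|g_{i}(v)| = \dist(v,W_{i})$. Two adjacent vertices outside $W_{i}$ have the same value of $a_{i}$. Their $i$th coordinates differ by at most $1$ and both differ from this value, so $g_{i}$ has the same sign at both. It follows that $g_{i}$ changes by at most $1$ along every edge of the grid. Also $g_{i}(v) \geq 0$ if $v_{i} = 1$, and $g_{i}(v) \leq 0$ if $v_{i} = L$.

For $p \in [1,L]^{m}$ let $v(p)$ be the random grid vertex obtained by rounding each $p_{i}$, independently, to $\lfloor p_{i} \rfloor$ or $\lceil p_{i} \rceil$ with expectation $p_{i}$. The functions $p \mapsto \ex\, g_{i}(v(p))$ are continuous, and by Theorem \ref{theo:miranda} they have a common zero $p$. By Theorem \ref{theo:mcdiarmid} and a union bound, some outcome $v$ of $v(p)$ satisfies $|g_{i}(v)| < r$ for all $i$. Then $v$ is within distance $r$ of every $W_{i}$, as required.
\end{proof}

\begin{lemm} \label{lemm:manyvalues}
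Let $j \colon [L]^{m} \to [L]$ satisfy $j(v) \notin \{v_{1}, \ldots, v_{m}\}$ for every $v$. Then there are $m+1$ vertices of $Q(m,L)$, at pairwise distance at most $m$, on which $j$ takes distinct values.
\end{lemm}
\begin{proof}
Let the \emph{type} of $v$ consist of $j(v)$ and the signs of the $m$ nonzero integers $v_{i} - j(v)$. For every type that occurs, consider the set of all $p \in [1,L]^{m}$ with $\|p - v\|_{\infty} \leq 1/2$ for some vertex $v$ of this type. These closed sets cover the cube. If such a set meets the facet $p_{i} = 1$, then the $i$th sign of its type is negative, and if it meets the facet $p_{i} = L$, then this sign is positive. So by Theorem \ref{theo:lebesgue} there are $m+1$ vertices of distinct types, any two of which differ by at most $1$ in every coordinate. If two of them had the same value of $j$, they would also have the same signs, and hence the same type.
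\end{proof}

We return to the parameters \eqref{eq:parameters} and construct the set $R$.

\begin{prop} \label{prop:separation}
Let $\Hs$ be $t$-bounded. There is a set $R \subseteq V(\Hs)$ such that
\begin{itemize}
\item[(i)] every realization of $P_{1}$ maps some vertex into $R$, and
\item[(ii)] every realization of $P_{2}$ maps some vertex to a vertex at distance at least $2$ from $R$.
\end{itemize}
\end{prop}
\begin{proof}
By Lemma \ref{lemm:markings} there are $L$-markings $\omega_{1}, \ldots, \omega_{K}$ such that at most $K/4$ of them fail to be clean on any given ball of radius $\rho$. By the same lemma there are $L'$-markings $\omega'_{1}, \ldots, \omega'_{K'}$ such that at least one of them is clean on any given ball of radius $\rho'$.

Next we choose tuples $I_{1}, \ldots, I_{K'} \in [K]^{m}$ with the following property.
\begin{itemize}
\item[$(*)$] For every $Y \subseteq [K]$ with $|Y| \leq K/4$ there are at most $b$ indices $a$ with $I_{a} \in Y^{m}$.
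\end{itemize}
Such tuples exist. Indeed, $K' \leq 2^{m}$ and $K = mb$, so independent uniformly random tuples violate $(*)$ with probability at most
\[
2^{K}(K')^{b+1}4^{-m(b+1)} \leq 2^{K - m(b+1)} < 1.
\]
For $a \in [K']$ let $R_{a}$ be the set of all vertices $x$ such that
\begin{itemize}
\item $\omega'_{a}$ is clean on $B_{\rho}(x)$, and
\item for no entry $c$ of $I_{a}$ is $\omega_{c}$ clean on $B_{\rho/2}(x)$.
\end{itemize}
We set $R = R_{1} \cup \cdots \cup R_{K'}$.

To prove (i), let $\phi$ be a realization of $P_{1}$, and let $y$ be the image of the root of the tree in $P_{1}$. Choose $a$ such that $\omega'_{a}$ is clean on $B_{\rho'}(y)$. Apply Lemma \ref{lemm:walls} to the $m$ markings indexed by the entries of $I_{a}$, with $r = \rho/2 - 1$. This is allowed, since $r \geq \rho/3$ and hence
\[
2m\exp(-2r^{2}/m) \leq 2t^{9}\exp(-2t/9) < 1.
\]
We obtain a grid vertex $v$ such that none of these markings is clean on $B_{\rho/2}(\phi(v))$. Moreover, $\dist(y, \phi(v)) + \rho \leq 2t^{15} + \rho \leq \rho'$, so $\omega'_{a}$ is clean on $B_{\rho}(\phi(v))$. Thus $\phi(v) \in R_{a}$.

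To prove (ii), suppose that $\phi$ is a realization of $P_{2} = Q(b,L')$ which maps every vertex to within distance $1$ of $R$. For every grid vertex $v$ choose an index $a(v)$ and a vertex $x(v) \in R_{a(v)}$ with $\dist(x(v), \phi(v)) \leq 1$, and put
\[
j(v) = \omega'_{a(v)}(x(v)).
\]
The marking $\omega'_{a(v)}$ is clean on $B_{\rho}(x(v))$. This ball contains $\phi(v)$, which has the labels $v_{1}, \ldots, v_{b}$. Hence $j(v) \notin \{v_{1}, \ldots, v_{b}\}$. By Lemma \ref{lemm:manyvalues} there are vertices $v^{0}, \ldots, v^{b}$, at pairwise distance at most $b$, on which $j$ takes distinct values. The vertices $x_{i} = x(v^{i})$ are then at pairwise distance at most $b + 2 \leq \rho/2$.

The indices $a_{i} = a(v^{i})$ are distinct. Indeed, $\omega'_{a_{i}}$ is constant on $B_{\rho}(x_{i})$, and this ball contains all of $x_{0}, \ldots, x_{b}$, so $a_{i} = a_{i'}$ would imply $j(v^{i}) = j(v^{i'})$.

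Let $Y$ be the set of those $c \in [K]$ for which $\omega_{c}$ is not clean on $B_{\rho}(x_{0})$. Then $|Y| \leq K/4$. For every $i$ we have $x_{i} \in R_{a_{i}}$ and $B_{\rho/2}(x_{i}) \subseteq B_{\rho}(x_{0})$, so every entry of $I_{a_{i}}$ lies in $Y$. This gives $b+1$ distinct indices $a$ with $I_{a} \in Y^{m}$, contradicting $(*)$.
\end{proof}

It remains to choose $q$. Given a large $n$, let $q$ be the smallest power of two with $q \geq (\log n)^{1/50}$. Then $3t^{21} = O((\log n)^{42/50})$, so by \eqref{eq:size} the graph $G$ has at most $n$ vertices. We attach a path at a vertex of degree less than $3$ to bring their number to exactly $n$.

Let $H$ have maximum degree at most $2^{(\log n)^{1/50}} \leq D$, and let $R$ be the set which Proposition \ref{prop:separation} gives for $\Hs$. By Observation \ref{obse:realization}, every copy of $G$ in $H$ contains the images of a realization of $P_{1}$ and of a realization of $P_{2}$. So it contains a vertex of $R$, and a vertex at distance at least $2$ from $R$ in $\Hs$. Since $H$ is a subgraph of $\Hs$, the latter vertex is also at distance at least $2$ from $R$ in $H$. Theorem \ref{theo:main} follows. \hfill $\qed$

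\end{document}
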